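\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{proposition}{section}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FL}{\mathcal{F}L}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\case}[1]{\medskip\noindent$\bullet$ \textbf{CASE #1.}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \textbf{STEP #1.}}

\begin{document}

\title[Global well-posedness for the periodic quartic gKdV]{Global well-posedness of the periodic quartic gKdV on the support of the Gibbs measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

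\begin{abstract}
We prove that the periodic quartic gKdV is globally well-posed in the Fourier-Lebesgue space $\FL^{s,p}(\T)$ for $2\le p\le\frac52$ and $\frac12<s\le\frac35$. When $s<1-\frac1p$ this space has full Gibbs measure, so the known almost sure global theory becomes deterministic. Solutions are unique in $L^\infty_tH^{\frac13+}$, with no auxiliary space. After a gauge transformation their nonlinear part lies in $H^{3s-1-}$, and both this exponent and the threshold $s=\frac12$ are optimal for our smoothing estimate. We also construct global solutions for all data in $H^\sigma(\T)$, $\sigma>\frac13$.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the quartic generalized Korteweg-de Vries (gKdV) equation
\begin{align}
\left\{
\begin{array}{ll} \partial_{t}u + \partial_{x}^{3}u = \frac{1}{4}\partial_{x}(u^{4}), \ \ x\in \T,\ t\in\R,\\
u(x,0) = u_{0}(x),
\end{array} \right.
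\label{gKdV}
\end{align}
on $\T=\R/2\pi\mathbb Z$, with Lebesgue measure normalized to have mass one. All data and solutions are real-valued and have mean zero.

Smooth solutions conserve the $L^2$-norm and the Hamiltonian $\frac12\int u_x^2+\frac1{20}\int u^5$. Let $\rho$ be the law of $\sum_{n\ne0}|n|^{-1}g_ne^{inx}$, where $g_1,g_2,\dots$ are independent standard complex Gaussians and $g_{-n}=\overline{g_n}$. For $B>0$, the Gibbs measure \cite{LRS,B3} is the probability measure
\begin{align}
d\mu=Z^{-1}f(u)\,d\rho,\qquad f(u)=\chi_{\{\|u\|_2\le B\}}e^{-\frac1{20}\int u^5}.
\label{gibbs}
\end{align}
A typical sample lies in $H^\sigma$ exactly when $\sigma<\frac12$. It also lies in the space $\FL^{s,p}$, with norm $\||n|^s\hat u(n)\|_{\ell^p}$, when $s<1-\frac1p$.

The deterministic theory in Sobolev spaces stops just short of these data. Staffilani \cite{S1} proved global well-posedness of \eqref{gKdV} in $H^1$. Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT1} proved local well-posedness in $H^s$ for $s\ge\frac12$, and showed that the solution map is not $C^4$ for $s<\frac12$. Bao-Wu \cite{BW} made these solutions global for $s\ge\frac12$, and Molinet-Tanaka \cite{MT} proved unconditional uniqueness for $s>\frac12$.

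Let $S(t)=e^{-t\partial_x^3}$, and define the gauge transformation
\begin{align}
\G u(x,t)=u\Big(x-\int_0^t\!\!\int_\T u^3\,dx'dt',\,t\Big).
\label{gauge}
\end{align}
Richards \cite{R} showed that $\mu$-almost every $u_0$ gives a global solution with $\G u-S(t)u_0\in C_tH^{\frac12+\delta}$ for a small $\delta>0$, and that the gauged flow preserves $\mu$. Chapouto-Kishimoto \cite{CK} proved deterministic \emph{local} well-posedness in $\FL^{s,p}$ for $2<p<\infty$ and
\begin{align}
s>1-\frac1p-\frac{\min(p-2,2)}{8p}.
\label{CKrange}
\end{align}
They deduced almost sure global well-posedness and invariance of $\mu$ for \eqref{gKdV} itself, and they also treated higher powers. In both works, global solutions come from Bourgain's invariant measure argument \cite{B3}, so they exist only for almost every datum. Uniqueness is known only in auxiliary spaces of $X^{s,b}$ type.

We remove both restrictions and lower \eqref{CKrange} to $s>\frac12$ for $p\le\frac52$. By a \emph{solution} on an interval we mean a function which lies in $L^\infty_{\rm loc}H^\sigma$ for some $\sigma>\frac13$ and satisfies \eqref{gKdV} in the sense of distributions. Such a function is continuous with values in $H^{\sigma'}$ for $\sigma'<\sigma$, and its Fourier coefficients are $C^1$.

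\begin{theorem}[Global existence below $H^{\frac12}$]
Let $\frac13<\sigma\le\frac12$ and $u_0\in H^\sigma(\T)$. Then \eqref{gKdV} has a solution on $\R$. Every solution with datum $u_0$ is continuous with values in $H^\sigma$, conserves the $L^2$-norm, and satisfies
\[
\|u(t)\|_{H^\sigma}\le C(\sigma,\|u_0\|_{H^\sigma})(1+|t|)^{C(\sigma)}.
\]
\label{Thm:exist}
\end{theorem}

Our main result is the following.

\begin{theorem}[Global well-posedness for all data]
Let $2\le p\le\frac52$ and $\frac12<s\le\frac35$. For every $u_0\in\FL^{s,p}(\T)$ there is a solution $u\in C(\R;\FL^{s,p})$ of \eqref{gKdV}. It has the following properties, where $T,R>0$ are arbitrary.
\begin{enumerate}[(i)]
\item Every solution with datum $u_0$ agrees with $u$ on its interval of definition.
\item If $s'<3s-1$ and $\|u_0\|_{\FL^{s,p}}\le R$, then
\begin{align}
\|\G u-S(t)u_0\|_{C([-T,T];H^{s'})}\le C(s,s',T,R)\|u_0\|_{\FL^{s,p}}^4.
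\label{smoothing}
\end{align}
\item As maps from $\FL^{s,p}$ to $C([-T,T];\FL^{s,p})$, $u_0\mapsto\G u$ is Lipschitz on bounded sets and $u_0\mapsto u$ is continuous.
\item Suppose that $\frac13<\sigma\le\frac12$, $u_0\in H^\sigma$, and $u_0^k\to u_0$ in $H^\sigma$. Then any solutions $u^k$ on $[-T,T]$ with data $u_0^k$ converge to $u$ in $C([-T,T];H^\sigma)$.
\end{enumerate}
\label{Thm:GWP}
\end{theorem}

\begin{theorem}[Invariance of the Gibbs measure]
The space $\bigcap_{s<3/5}\FL^{s,5/2}$ has full Gibbs measure. Every $u_0$ in it gives a unique global solution, and $\G u-S(t)u_0\in C(\R;H^{s'})$ for all $s'<\frac45$. Both $u_0\mapsto u(t)$ and $u_0\mapsto\G u(t)$ preserve this space and the measure $\mu$.
\label{Thm:inv}
\end{theorem}

The invariance of $\mu$ is due to \cite{R,CK}. We include a short proof, since it follows quickly from unconditional uniqueness.

\begin{remark}
Suppose that $2\le p\le\infty$ and $s>\max(\frac12,\frac9{10}-\frac1p)$. By H\"older's inequality, $\FL^{s,p}$ embeds in $\FL^{\tilde s,5/2}$ for some $\tilde s>\frac12$. All such data therefore have unique global solutions in the larger space. This covers the whole range \eqref{CKrange}, and every sequence of coefficients with $|\hat u_0(n)|\lesssim|n|^{-\alpha}$, $\alpha>\frac9{10}$. For \eqref{gKdV}, part (i) also identifies the solutions of \cite{CK} with those given by the compactness method of \cite{ORT}. This comparison was left open in \cite{CK}.
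\end{remark}

\begin{remark}
The estimate \eqref{smoothing} is false for $s'>3s-1$, even with $\FL^{s',\infty}$ in place of $H^{s'}$; see Section \ref{Sec:opt}. In particular, for $s<\frac12$ its $\FL^{s,p}$ version fails with no gain of regularity at all. In this sense the threshold $s=\frac12$ is optimal.
\label{Rem:opt}
\end{remark}

\begin{remark}
We do not know whether solutions are unique for \emph{every} $u_0\in H^\sigma$ when $\frac13<\sigma<\frac12$. By the compactness in Section \ref{Sec:apriori}, this is equivalent to global well-posedness in $H^\sigma$. We obtain uniqueness and continuity on a dense $G_\delta$ subset of $H^\sigma$ of full Gibbs measure. We do not claim that the exponents $\frac13$ and $\frac52$ are optimal. In rougher classes, non-unique weak solutions of gKdV have been constructed by convex integration \cite{GMPR}.
\label{Rem:open}
\end{remark}

\subsection{Global-in-time solutions}

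The bound in Theorem \ref{Thm:exist} takes the place of the invariant measure. Its proof starts from the $L^6$ Strichartz estimate at frequency $M$ on time intervals of length $M^{-1}$. This estimate was derived from decoupling by Schippa \cite{Sch}. As in Koch-Tzvetkov \cite{KTz}, we sum over short intervals, but we choose them according to the size of $\int|u|^{9/2}$. The outcome is an $L^6$ bound for solutions of any size, with only an $\eps$ loss.

We then estimate the flow of mass across the frequency $N$, using a correction term as in the $I$-method \cite{CKSTT0}. In unit time this flow is essentially $O(N^{1-5\sigma})$. The mass above $N$ is $O(N^{-2\sigma})$, and the former is smaller when $\sigma>\frac13$. For earlier a priori bounds below a well-posedness threshold, see \cite{KT,CCT}.

\subsection{Nonlinear smoothing}

Put $v=S(-t)\G u-u_0$. We show that every solution with datum in $\FL^{s,5/2}$ has $v\in H^{\frac12+}$. At each frequency scale we use the identity
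\[
\|v\|^2=\big(\|u\|^2-\|u_0\|^2\big)-2\langle v,u_0\rangle.
\]
The flux estimate bounds the first term. For the second, a divisor bound as in \cite{B1} shows that the resonant part of $v$ is controlled in $\FL^{0,1}$, so it is concentrated on few modes. It therefore correlates weakly with a datum which is bounded in $\ell^{5/2}$. This improves the regularity of $v$ by a fixed amount, and we iterate.

The non-resonant part is treated by integration by parts in time \cite{BIT,ET}. A cancellation in the second iteration is needed here, as it was in \cite{R}. For $p=2$, the exponent $3s-1$ was obtained by Oh-Stefanov \cite{OS}.

\subsection{The gauge transformation}

Let $u$ be a solution on $[0,T]$ and put $a(t)=S(-t)\G u(t)$. Then $\dot a=F(a,a,a,a)$, where
\begin{align}
\widehat{F(a_1,\dots,a_4)}(n)=\frac{in}4\sum_{n_1+\dots+n_4=n}\big(1-\#\{j:n_j=n\}\big)e^{it\Omega}\prod_{j=1}^4\hat a_j(n_j)
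\label{F}
\end{align}
and $\Omega=n_1^3+\dots+n_4^3-n^3$. Equivalently, with $u_j=S(t)a_j$,
\begin{align}
S(t)F(a_1,\dots,a_4)=\frac14\partial_x(u_1u_2u_3u_4)-\frac14\sum_{j=1}^4\Big(\int_\T\prod_{i\ne j}u_i\Big)\partial_xu_j.
\label{Fphys}
\end{align}
We always extend $a$ to $\R$ by $a(0)$ for $t<0$ and by $a(T)$ for $t>T$. The symmetry $u(x,t)\mapsto u(-x,-t)$ lets us consider positive times only.

Section \ref{Sec:lin} contains the linear estimates. The nonlinear estimates are stated in Section \ref{Sec:NL}. They give the local theory in Section \ref{Sec:LWP} and the three theorems in Section \ref{Sec:GWP}. Their proofs occupy Section \ref{Sec:NLproof}.

\section{Linear estimates}
\label{Sec:lin}

The letters $M,N,M_j,N_j$ denote powers of two which are at least $1$. We write $P_M$ for the projection to $M\le|n|<2M$, and $f_M=P_Mf$. The projections $P_M$, $P_{<M}$ and $P_{\ge M}$ are uniformly bounded on $L^q(\T)$ for $1<q<\infty$. The letter $I$ denotes a compact time interval of length at most $1$. The number $\eps>0$ is arbitrarily small and may change from line to line.

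\begin{lemma}
If $I=[t_0,t_1]$ has length at most $M^{-1}$, then
\begin{align*}
\|S(t)f_M\|_{L^6(I\times\T)}&\lesssim M^{\eps-\frac16}\|f_M\|_2,\\
\Big\|\int_{t_0}^tS(t-t')P_Mh(t')\,dt'\Big\|_{L^6(I\times\T)}&\lesssim M^{2\eps-\frac13}\|h\|_{L^{6/5}(I\times\T)}.
\end{align*}
\label{Lem:Str}
\end{lemma}

\begin{proof}
The first bound is from \cite{Sch}, and we recall the argument. By Bourgain-Demeter \cite[Theorem 2.2]{BD}, if $\Xi$ is an $M^{-1}$-separated subset of a fixed compact planar arc with nonzero curvature, then the averaged $L^6$-norm of $\sum_{\xi\in\Xi}c_\xi e^{i\xi\cdot y}$ over a ball of radius $\gtrsim M^2$ is $O(M^\eps\|c\|_{\ell^2})$. Apply this with $\xi=(n/M,n^3/M^3)$ and $y=(Mx,M^3t)$, separately for each sign of $n$. It bounds the average over $0\le x\le2\pi M$, $|t-t_0|\le M^{-1}$, and periodicity in $x$ gives the claim. The second bound follows by duality and the Christ-Kiselev lemma \cite{ChK}.
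\end{proof}

For a function $a$ of $(x,t)$, set
\[
|a|_\sigma=\sup_MM^\sigma\|a_M\|_{L^\infty_tL^2_x},\qquad
\|a\|_Z=|a|_\sigma+\sup_MM^{\sigma-1}\|\dot a_M\|_{L^6_tL^2_x}.
\]
For a function $f$ on $\T$, set $W(f)=\sum_M\|f_M\|_\infty$.

\begin{lemma}
If $\frac25<\sigma\le\frac12$, then
\[
\|S(t)a_M\|_{L^6(I\times\T)}\lesssim M^{\eps-\sigma}\|a\|_Z,\qquad
\|W(S(t)a)\|_{L^{18}(I)}\lesssim\|a\|_Z^{1/3}|a|_\sigma^{2/3}.
\]
\label{Lem:Z}
\end{lemma}

\begin{proof}
Split $I$ into at most $M$ intervals $I'$ of length at most $M^{-1}$. By Lemma \ref{Lem:Str} and Minkowski's inequality, the $L^6$-norm over $I'$ is
\[
\lesssim M^{\eps-\frac16}\big(\|a_M\|_{L^\infty L^2}+M^{-\frac56}\|\dot a_M\|_{L^6(I';L^2)}\big).
\]
Summing sixth powers gives the first bound. By Bernstein's inequality, $S(t)a_M$ is $O(M^{\frac16-\sigma+\eps}\|a\|_Z)$ in $L^6_tL^\infty_x$ and $O(M^{\frac12-\sigma}|a|_\sigma)$ in $L^\infty_{t,x}$. Interpolation gives the power $M^{\frac7{18}-\sigma+\eps}$ in $L^{18}_tL^\infty_x$, which is summable.
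\end{proof}

Let $\A(I)$ be the space of functions $f(t)=\int e^{it\tau}d\nu(\tau)$ on $I$, where $\nu$ is a finite $L^2(\T)$-valued measure. The norm is the infimum of the total variation of $\nu$, and it controls the norm of $C(I;L^2)$. We write $[f]_I=\|f-f(\min I)\|_{\A(I)}$.

\begin{lemma}
Let $f\in H^1(I;L^2)$ and $\Lambda\ge2$. Then
\[
[f]_I\lesssim X+\Lambda^{-\frac12}\|\dot f\|_{L^2(I;L^2)},
\]
where $X$ may be any of the following:
\begin{enumerate}[(a)]
\item $\log\Lambda\cdot\sup_\tau\|\int_Ie^{-it\tau}\dot f\,dt\|_2$;
\item $\log\Lambda\cdot\sum_j[f]_{I_j}$, for any partition of $I$ into intervals $I_j$;
\item $\log\Lambda\cdot\|f\|_{L^\infty(I;L^2)}+\Lambda^{\frac12}\|f\|_{L^2(I;L^2)}$.
\end{enumerate}
In particular, $[f]_I\lesssim\|\dot f\|_{L^2(I;L^2)}$.
\label{Lem:A}
\end{lemma}

\begin{proof}
Let $t_0=\min I$ and $h(\tau)=\int_Ie^{-it\tau}\dot f\,dt$. For $t\in I$,
\[
f(t)-f(t_0)=\frac1{2\pi}\int\frac{e^{it\tau}-e^{it_0\tau}}{i\tau}h(\tau)\,d\tau.
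\]
The fraction has $\A(I)$-norm $O(\langle\tau\rangle^{-1})$, so $[f]_I\lesssim\int\langle\tau\rangle^{-1}\|h(\tau)\|_2d\tau$. Cauchy-Schwarz and Plancherel handle $|\tau|>\Lambda$, and (a) follows. For (c), integrate by parts in $h$ and use Plancherel again. For (b), split $h$ according to the partition. On $I_j$, a function $e^{it\tau'}$ contributes $O(|\tau'|\langle\tau-\tau'\rangle^{-1})$ to $h$. Now use
\[
\frac{|\tau'|}{\langle\tau\rangle\langle\tau-\tau'\rangle}\le\frac1{\langle\tau\rangle}+\frac1{\langle\tau-\tau'\rangle},
\]
integrate over $|\tau|\le\Lambda$, and superpose.
\end{proof}

\section{Nonlinear estimates}
\label{Sec:NL}

We state three propositions here and prove them in Section \ref{Sec:NLproof}.

Fix an even smooth function $\chi$ supported in $[-1,1]$, with $\chi(\xi)=1-\xi^2$ for $|\xi|\le\frac12$ and $0\le\chi\le\frac34$ elsewhere. Define
\[
E_N(f)=\sum_n\big(1-\chi(n/N)\big)|\hat f(n)|^2\sim\sum_n\min(1,n^2/N^2)|\hat f(n)|^2.
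\]

\begin{proposition}[Strichartz and flux estimates]
Solutions conserve the $L^2$-norm. Let $\frac13<\sigma\le\frac12$, fix $N$, and put
\[
c_M=\min(1,N^{1-\sigma}M^{-1})\ \text{ for }M\le N,\qquad c_M=M^{-\sigma}\ \text{ for }M\ge N.
\]
Let $u$ be a solution on $I$ with $\|u_M(t)\|_2\le Ac_M$ for all $M$ and $t$. Then, with constants depending only on $A,\sigma,\eps$,
\begin{align}
\|u_M\|_{L^6(I\times\T)}&\lesssim(M+N)^\eps c_M,\label{NLStr}\\
|E_N(u(t))-E_N(u(t'))|&\lesssim N^{1-5\sigma+\eps}+N^{-2}\|P_{<N/16}u\|_{L^\infty(I;L^5)}^5\label{flux}
\end{align}
for $t,t'\in I$.
\label{Prop:flux}
\end{proposition}

If $|u|_\sigma\le A$, the hypothesis holds for every $N$. Since $u$ is then bounded in $L^5$, the right-hand side of \eqref{flux} is $O(N^{1-5\sigma+\eps})$.

For the rest of this section and in Section \ref{Sec:LWP}, we fix $\frac12<s\le\frac35$ and put
\begin{align}
\delta=s-\tfrac12,\qquad\sigma=\tfrac25+\delta,\qquad\beta=\tfrac35+2\delta.
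\label{exponents}
\end{align}
Then $\|f_M\|_2\lesssim M^{-\sigma}\|f\|_{\FL^{s,5/2}}$ and
\begin{align}
3s-1\le\beta\le\min\big(\tfrac85\sigma,\ 4\sigma-1,\ \tfrac25+\sigma\big),\qquad\beta+\sigma=2s+\delta.
\label{numerology}
\end{align}

Let $\mathcal R_M$ be the part of $P_MF$ in which $|\Omega|\le M^2/10$ and no two of $-n,n_1,\dots,n_4$ sum to zero. Fix a real Schwartz function $\varphi$ with integral one and Fourier support in $[-1,1]$. For a given $M$, let $Q$ be convolution in time with $\Lambda_1\varphi(\Lambda_1t)$, where $\Lambda_1=M^2/50$. Set
\[
Y_M(t)=\int_0^tQ\,\mathcal R_M(Qa,Qa,Qa,Qa)\,dt',
\]
understood as a sum over the dyadic frequencies of the four inputs.

\begin{proposition}[Reduction to the resonant part]
Let $u,u'$ be solutions on $[0,T]$, $T\le1$, with $|u|_\sigma,|u'|_\sigma\le R$. Then
\begin{align}
\|a\|_Z\lesssim_R|a|_\sigma,\quad\|a-a'\|_Z\lesssim_R|a-a'|_\sigma,\quad\|\dot a_M\|_{L^6L^2}\lesssim M\|a\|_Z^4.
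\label{Zbound}
\end{align}
For $M$ larger than an absolute constant $M_0$, and $t\in[0,T]$,
\begin{align}
a_M(t)-a_M(0)=\B_M(t)-\B_M(0)+G_M(t)+Y_M(t).
\label{decomp}
\end{align}
Here $\B_M$ is quadrilinear in $a$, and $G_M$ is a sum of quadrilinear and heptilinear expressions in $a$ which vanish at $t=0$. They satisfy
\begin{align}
\|G_M\|_{\A([0,T])}+\|\B_M\|_{L^\infty L^2}&\lesssim M^{-\beta+\eps}(\|a\|_Z^4+\|a\|_Z^7),\label{Gbound}\\
\|\B_M\|_{\A(I)}&\lesssim M^{-\beta}\Big(\sup_{M'\le2M}(M')^\sigma\|a_{M'}\|_{\A(I)}\Big)^4,\label{Bbound}\\
\|\dot\B_M\|_{L^2(I;L^2)}+\|\dot Y_M\|_{L^2(I;L^2)}&\lesssim M^2\|a\|_Z^4.\label{crude}
\end{align}
The bounds \eqref{Gbound}-\eqref{crude} hold in multilinear form, and so apply to differences.
\label{Prop:red}
\end{proposition}

\begin{proposition}[Resonant estimates]
Let $b_j=P_{M_j}b_j$ for $j=1,\dots,4$, and put
\[
N=\max(M,M_1,\dots,M_4),\qquad D=MM_1M_2M_3M_4/N^4.
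\]
For $m$ of the indices, let $\|b_j\|=\|b_j\|_{\A(I)}$. For the other $4-m$, assume that $b_j$ is independent of time and let $\|b_j\|=\|\hat b_j\|_{\ell^{5/2}}$. Let $\tau\in\R$ and
\[
h=\int_Ie^{-it\tau}\mathcal R_M(b_1,\dots,b_4)\,dt.
\]
Then $h=0$ unless $D\gtrsim1$. With $\kappa=\frac{9-m}{20}$ and any $1\le\Lambda\le\min(|I|^{-1},N^{\frac12})$,
\begin{align}
\|h\|_2\lesssim N^\eps M\Lambda^{\kappa-1}D^\kappa\prod_j\|b_j\|,\qquad
\|\hat h\|_{\ell^1}\lesssim N^\eps MD^{\frac25}\prod_j\|b_j\|.
\label{res}
\end{align}
\label{Prop:res}
\end{proposition}

\section{Local well-posedness}
\label{Sec:LWP}

The next proposition gives smoothing and uniqueness for solutions which are only assumed to be bounded in the norm $|\cdot|_\sigma$.

\begin{proposition}
Let $u$ be a solution on $[0,T]$, $T\le1$, with $|u|_\sigma\le R$ and $\|u_0\|_{\FL^{s,5/2}}\le R$. Put $v=a-u_0$. Then, with constants depending only on $R,s,\eps$,
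\begin{align}
\|v_M\|_{L^\infty L^2}\lesssim M^{1-3s+\eps}.
\label{loc1}
\end{align}
There is $T_0=T_0(R,s)>0$ such that, if $T\le T_0$ and $u'$ is a second such solution, then
\begin{align}
\|v_M-v_M'\|_{L^\infty L^2}&\lesssim M^{1-3s+\eps}\|u_0-u_0'\|_{\FL^{s,5/2}},\label{loc2}\\
\|v_M\|_{L^\infty L^2}&\lesssim M^{1-3s+\eps}\|u_0\|^4_{\FL^{s,5/2}}.\label{loc3}
\end{align}
\label{Prop:local}
\end{proposition}

\begin{proof}
Define
\[
\|v\|_{r,\lambda}=\sup_M\ \sup_{I\subset\R,\ |I|\le M^{-\lambda}}M^r\|v_M\|_{\A(I)}.
\]
We apply Lemma \ref{Lem:A}(a),(b) with $\Lambda=M^6$. By \eqref{Zbound} and \eqref{crude}, its last term is then $O(M^{-1})$. Since $v$ is constant on each side of $[0,T]$, part (b) gives
\begin{align}
[v_M]_I\lesssim M^\eps[v_M]_{I\cap[0,T]}+M^{-1}\|a\|_Z.
\label{restrict}
\end{align}
Frequencies $M\le M_0$ are controlled by \eqref{Zbound}.

\step{1} \emph{The resonant term.} Suppose that $\sigma\le r\le s$, that $3(s-r)\le\lambda\le\frac32$, and that $\|v\|_{r,\lambda}\lesssim1$. We claim that, for $0\le\lambda'\le\lambda$ and $|I|\le M^{-\lambda'}$,
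\begin{align}
[Y_M]_I\lesssim M^{\lambda-\lambda'-r-2\delta+\eps},\qquad\sup_{0\le t\le T}\|\hat Y_M(t)\|_{\ell^1}\lesssim M^{1+\lambda-3r+\eps}.
\label{Y}
\end{align}

Insert $Qa=u_0+Qv$ and decompose the inputs dyadically. Consider a term with $m$ factors $Qv$, on an interval of length at most $N^{-\lambda}$. As $Q$ is an average of time translations, each factor $Qv_{M_j}$ has $\A$-norm $O(M_j^{-r})$ there. By the definition of $D$,
\[
M\prod_jM_j^{-r}=M^{1+r}N^{-4r}D^{-r}.
\]
If $m\le3$, the frequencies of the factors $u_0$ have product at least $N^{3-m}D$. These factors thus supply the further gain $(N^{3-m}D)^{r-s}$.

Use \eqref{res} with $\Lambda=N^{3(s-r)}$, which is at most $\min(N^\lambda,N^{3/10})$. For $m\le3$ we have $\kappa\le s$ and $\Lambda^{\kappa-1}N^{(3-m)(r-s)}\le\Lambda^{-7/10}$. For $m=4$ we have $\kappa=\frac14\le r$. In every case the powers of $D$ are nonpositive, and we gain at least $\Lambda^{-2/3}$ in the first estimate. Hence
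\[
\|h\|_2\lesssim M^{1+r}N^{-2r-2s+\eps},\qquad\|\hat h\|_{\ell^1}\lesssim M^{1+r}N^{-4r+\eps}.
\]
An interval of length $M^{-\lambda'}$ is a union of $O(M^{-\lambda'}N^\lambda)$ intervals of length at most $N^{-\lambda}$. Each $N\ge M$ comes from $O(N^\eps)$ dyadic quadruples, and the sums over $N$ converge because $\lambda<4r$. The outer operator $Q$ in $Y_M$ only averages these bounds over translated intervals. Lemma \ref{Lem:A}(a) now gives the first bound in \eqref{Y}. The second is the $\ell^1$ estimate on $[0,t]$ with $\tau=0$.

\step{2} \emph{If $\sigma\le r\le s$ and $|v|_r\lesssim1$, then $\|v\|_{r,3(s-r)}\lesssim1$.} By Lemma \ref{Lem:A}(a) and \eqref{Zbound},
\[
[v_M]_I\lesssim M^{1-\sigma+\eps}|I|^{\frac56}+M^{-1}.
\]
Since $r\le\sigma+\frac1{10}$, this gives $\|v\|_{r,3/2}\lesssim1$.

Now suppose that $\|v\|_{r,\lambda}\lesssim1$ with $3(s-r)<\lambda\le\frac32$. Put $\lambda'=\max(\lambda-\delta,3(s-r))$, and let $I\subset[0,T]$ have length at most $M^{-\lambda'}$. Split $I$ into $O(M^\delta)$ intervals of length at most $(2M)^{-\lambda}$. Then \eqref{Bbound} and Lemma \ref{Lem:A}(b) give $[\B_M]_I\lesssim M^{\delta-\beta+\eps}$. Together with \eqref{decomp}, \eqref{Gbound} and \eqref{Y}, this yields
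\[
[v_M]_I\lesssim M^{\delta-\beta+\eps}+M^{-r-\delta+\eps}.
\]
As $\beta-\delta>s$, \eqref{restrict} shows that $\|v\|_{r,\lambda'}\lesssim1$. Finitely many repetitions prove the assertion.

\step{3} \emph{If $\sigma\le r\le s$ and $|v|_r\lesssim1$, then $|v|_{r+\delta/6}\lesssim1$.} By Step 2 and \eqref{Y}, $\|\hat Y_M\|_{\ell^1}\lesssim M^{1+3s-6r+\eps}$. By \eqref{decomp} and \eqref{Gbound}, $\|v_M-Y_M\|_2\lesssim M^{-\beta+\eps}$, so $\|Y_M\|_2\lesssim M^{-r}$. We estimate $\hat Y_M$ in $\ell^{5/3}$ by interpolation and use \eqref{numerology}:
\begin{align*}
\sum_n|\hat v_M(n)\hat u_0(n)|&\lesssim M^{-\beta-\sigma+\eps}+\|\hat Y_M\|_{\ell^1}^{1/5}\|Y_M\|_2^{4/5}M^{-s}\\
&\lesssim M^{-2r-\frac25\delta+\eps}.
\end{align*}
Since $E_N(a(t))=E_N(u(t))$, expanding $E_N(u_0+v)$ gives
\[
E_N(v(t))\lesssim|E_N(u(t))-E_N(u_0)|+\sum_M\min(1,M^2/N^2)\sum_n|\hat v_M(n,t)\hat u_0(n)|.
\]
By Proposition \ref{Prop:flux}, the first term is $O(N^{1-5\sigma+\eps})=O(N^{-2s-3\delta+\eps})$. Therefore $\|v_N\|_2^2\lesssim E_N(v)\lesssim N^{-2r-\frac25\delta+\eps}$, which suffices.

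\step{4} \emph{Conclusion.} We know that $|v|_\sigma\lesssim1$. Repeating Step 3 gives $|v|_s\lesssim1$, and then Step 2 gives $\|v\|_{s,0}\lesssim1$. Now use \eqref{Y} with $r=s$ and $\lambda=\lambda'=0$, together with \eqref{decomp}-\eqref{Bbound}. Since $\beta\ge3s-1$, we obtain \eqref{loc1}.

For two solutions, let $z=v-v'$ and
\[
\Delta=\|z\|_{s,0}+\|u_0-u_0'\|_{\FL^{s,5/2}}<\infty.
\]
By \eqref{Zbound}, $\|a-a'\|_Z\lesssim\Delta$. The estimates just used for \eqref{loc1} are multilinear. With \eqref{restrict} for $z$, they give $\|z_M\|_{\A(I)}\lesssim M^{1-3s+\eps}\Delta$ for all $I$. We also have $\|z_M\|_{\A(I)}\lesssim\|\dot z_M\|_{L^2L^2}\lesssim T^{1/3}M\Delta$. Hence
\[
\|z\|_{s,0}\le C\sup_M\min(M^{-\delta},T^{1/3}M^2)\,\Delta\le\tfrac12\Delta
\]
if $T\le T_0$. Thus $\Delta\le2\|u_0-u_0'\|_{\FL^{s,5/2}}$, and \eqref{loc2} follows.

Taking $u'=0$ shows that $\|a\|_Z+\|v\|_{s,0}\lesssim\|u_0\|_{\FL^{s,5/2}}$. Every term on the right of \eqref{decomp} has degree at least four, and so does the last bound in \eqref{Zbound}. This gives \eqref{loc3}.
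\end{proof}

\section{Global well-posedness and invariance of the Gibbs measure}
\label{Sec:GWP}

\subsection{A priori bounds}
\label{Sec:apriori}

\begin{proposition}
Let $\frac13<\sigma\le\frac12$ and $\gamma=\frac12\min(3\sigma-1,1-\sigma)$. Suppose that $\|P_Mu_0\|_2\le RM^{-\sigma}$ for all $M$, and let $u$ be a solution on $[0,T]$. There is $C=C(R,\sigma)\ge1$ such that
\begin{align}
|E_N(u(t))-E_N(u_0)|\le C(1+T)N^{-2\sigma-\gamma}
\label{apriori}
\end{align}
for all $t\in[0,T]$ and $N\ge N_0:=(C(1+T))^{1/\gamma}$. In particular, $|u|_\sigma\lesssim_RN_0^\sigma$.
\label{Prop:apriori}
\end{proposition}

\begin{proof}
Note that $E_N(u_0)\lesssim R^2N^{-2\sigma}$. By definition, $|u|_{\sigma_0}<\infty$ for some $\sigma_0\in(\frac13,\sigma]$. Proposition \ref{Prop:flux} gives $E_N(u(t))\lesssim_uN^{-2\sigma}+N^{1-5\sigma_0+\eps}$, so we may replace $\sigma_0$ by $\min(\sigma,\sigma_0+\frac14(3\sigma_0-1))$. After finitely many steps, $|u|_\sigma<\infty$. One more application of Proposition \ref{Prop:flux} shows that the terms in
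\[
\Theta(t)=\sup_{N\ge N_0}N^{2\sigma}|E_N(u(t))-E_N(u_0)|
\]
tend to zero uniformly as $N\to\infty$. So $\Theta$ is continuous, and $\Theta(0)=0$.

Suppose that $\Theta\le2$ on $[0,t_1]$. Then $E_N(u(t))\lesssim_RN^{-2\sigma}$ there for all $N\ge N_0$. With conservation of the $L^2$-norm, this verifies the hypothesis of Proposition \ref{Prop:flux} for each $N\ge N_0$, with $A$ depending only on $R$ and $\sigma$. By Bernstein's inequality,
\[
\|P_{<N/16}u\|_5\lesssim\sum_{M<N}M^{\frac3{10}}c_M\lesssim N^{\frac3{10}(1-\sigma)}.
\]
The right-hand side of \eqref{flux} is therefore $O(N^{-2\sigma-\gamma})$. Adding over unit intervals gives \eqref{apriori} on $[0,t_1]$, with $C$ independent of $N_0$. By the choice of $N_0$, we have $\Theta\le1$ on $[0,t_1]$. Continuity completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:exist}]
We have $\|f\|_{H^\sigma}^2\sim\sum_NN^{2\sigma}E_N(f)$. So \eqref{apriori} and conservation of the $L^2$-norm give the polynomial bound. For $N\ge N_0$ they also give
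\[
\|P_{\ge N}u(t)\|_{H^\sigma}^2\lesssim\sum_{N'\ge N}(N')^{2\sigma}E_{N'}(u_0)+C(1+T)N^{-\gamma}.
\]
The right-hand side tends to zero uniformly for $u_0$ in a compact subset of $H^\sigma$. Each Fourier coefficient is uniformly Lipschitz in time, by the equation. Hence $u\in C([0,T];H^\sigma)$, and the Arzel\`a-Ascoli theorem yields:
\begin{quote}
$(*)$ If $u_0^k\to u_0$ in $H^\sigma$, then any solutions with data $u_0^k$ have a subsequence which converges in $C([0,T];H^\sigma)$ to a solution with datum $u_0$.
\end{quote}
The limit solves the equation because $H^\sigma\subset L^4$. For data in $H^1$, global solutions exist by \cite{S1}. Apply $(*)$ to the data $P_{<2^k}u_0$ and use a diagonal argument in $T$.
\end{proof}

\subsection{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{Thm:GWP}]
For $s'>s$ we have $H^{s'}\subset\FL^{s,p}\subset\FL^{s,5/2}$, and $3s-1>s$. Theorem \ref{Thm:exist} provides a global solution. Let $u$ be any solution on $[0,T]$ with $\|u_0\|_{\FL^{s,p}}\le R$. Proposition \ref{Prop:apriori} bounds $|u|_\sigma$ in terms of $R$ and $T$, with $\sigma$ as in \eqref{exponents}.

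The gauged equation is autonomous. We may therefore apply \eqref{loc1} on successive unit intervals, restarting from $\G u(t)$, which is a translate of $u(t)$. This shows that $\G u-S(t)u_0\in C([0,T];H^{s'})$ for all $s'<3s-1$, and that $\|u(t)\|_{\FL^{s,p}}$ is bounded in terms of $R$ and $T$. The time $T_0$ is thus uniform on $[0,T]$.

Iterating \eqref{loc2} proves the Lipschitz bound in (iii), and iterating \eqref{loc3} then proves (ii). We recover $u$ from $\G u$ by the translation $\int_0^t\int(\G u)^3$, which depends continuously on $\G u$. Translations act strongly continuously on $\FL^{s,p}$. This gives (i), the rest of (iii), and the continuity of $u$ in time. Finally, (iv) follows from (i) and $(*)$.
\end{proof}

We also justify Remark \ref{Rem:open}. Let $d_T(u_0)$ be the diameter in $C([-T,T];H^\sigma)$ of the set of solutions with datum $u_0$. By $(*)$, $d_T$ is upper semicontinuous on $H^\sigma$. It vanishes on the dense set $H^\sigma\cap\FL^{s,5/2}$. So the common zero set of $d_1,d_2,\dots$ is a dense $G_\delta$, and $(*)$ gives continuous dependence at its points.

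\subsection{Optimality}
\label{Sec:opt}

We prove Remark \ref{Rem:opt} with the frequency configuration of \cite{CKSTT1}. For $s\in\R$ and large $N$, let
\[
\phi=2\cos6x+2N^{-s}\big(\cos(N-4)x+\cos(N+4)x+\cos(2N+1)x\big).
\]
Then $\|\phi\|_{\FL^{s,p}}\sim1$. Up to order, the only way to write $2N-1$ as a sum of four frequencies of $\phi$ is
\[
2N-1=6+(N-4)-(N+4)+(2N+1),
\]
and for this sum $\Omega=90$. Take $u_0=\eta\phi$ and let $\eta\to0$ with $N$ fixed. By Theorem \ref{Thm:GWP}, $a=\eta\phi+O_N(\eta^4)$ in $C([0,T];H^{3/5})$. Inserting this in \eqref{F} gives
\[
\hat a(2N-1,t)=6i(2N-1)N^{-3s}\eta^4\int_0^te^{90it'}dt'+O_N(\eta^7).
\]
An estimate of the form \eqref{smoothing} in $\FL^{s',\infty}$ would force $N^{s'+1-3s}\lesssim1$, that is, $s'\le3s-1$.

\subsection{Invariance of the Gibbs measure}

\begin{proof}[Proof of Theorem \ref{Thm:inv}]
The $\rho$-expectation of $\|u\|_{\FL^{s,5/2}}^{5/2}$ is finite for $s<\frac35$. In view of Theorem \ref{Thm:GWP}, only the invariance of $\mu$ remains.

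Let $d\mu_N=Z_N^{-1}f(P_{<N}u)\,d\rho$, with $f$ as in \eqref{gibbs}. These densities are bounded in $L^2(\rho)$, and $\mu_N\to\mu$ in total variation; see \cite{B3} and \cite[Section 5.1]{R}. Let $u^N$ solve
\[
\partial_tu^N+\partial_x^3u^N=\tfrac14P_{<N}\partial_x\big((u^N)^4\big),\qquad u^N(0)=P_{<N}u_0.
\]
By Liouville's theorem and the two conservation laws, the law of $u^N(t)$ under $\mu_N$ is independent of $t$. Hence, uniformly in $N$ and $t$,
\[
\mathbb E_{\mu_N}\|P_Mu^N(t)\|_2^{2q}\lesssim_qM^{-q},\qquad\mathbb E_{\mu_N}\|P_M\partial_tu^N(t)\|_2^2\lesssim M^6.
\]
Differentiating $\|P_Mu^N\|_2^{40}$ in time and using Cauchy-Schwarz, we find
\[
\mathbb E_{\mu_N}\sup_{0\le t\le T}\|P_Mu^N\|_2^{40}\lesssim_TM^{3-\frac{39}2}.
\]
So $X_N=\|u^N\|_{C([0,T];H^{2/5})}$ has bounded expectation under $\mu_N$.

Fix $u_0\in\FL^{s,5/2}$ with $s>\frac12$. Any subsequence of $u^N$ along which $X_N\le R$ is precompact in $C([0,T];H^{3/8})$. Its limit points are solutions, so they equal $u$ by Theorem \ref{Thm:GWP}(i). If $\Phi$ is bounded and continuous on $L^2$, it follows that
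\[
\chi_{\{X_N\le R\}}\big(\Phi(u^N(t))-\Phi(u(t))\big)\to0\qquad\mu\text{-almost surely}.
\]
Let $N\to\infty$ and then $R\to\infty$. We obtain
\[
\int\Phi(u(t))\,d\mu=\lim_N\int\Phi(u^N(t))\,d\mu_N=\lim_N\int\Phi(P_{<N}u_0)\,d\mu_N=\int\Phi\,d\mu.
\]

For the gauged flow we argue as in \cite{CK}. The measure $\mu$ is invariant under translations, both flows commute with translations, and the shift in \eqref{gauge} is unchanged when $u_0$ is translated. Averaging over all translations of $u_0$ shows that $\G u(t)$ and $u(t)$ have the same law.
\end{proof}

\section{Proof of nonlinear estimates}
\label{Sec:NLproof}

\subsection{The Strichartz estimate for solutions}

We prove \eqref{NLStr}. Norms without a domain are taken over $I\times\T$. Note that $\|u\|_6<\infty$, since $H^{1/3}\subset L^6$. Let $\eta>0$ be small. For each $M$, split $I$ into intervals $I'$ with
\[
|I'|\le M^{-1},\qquad\int_{I'}\int_\T|u|^{9/2}\le\eta M^{-1-5\eps}.
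\]
We need $O_\eta\big(M^{1+5\eps}(1+\|u\|_6^{9/2})\big)$ of them.

In $P_M(u^4)$ we may replace $u^4$ by $u^4-(P_{<M/4}u)^4$. By H\"older's inequality, this has $L^{6/5}(I'\times\T)$-norm
\[
\lesssim\|P_{\ge M/4}u\|_{L^6(I'\times\T)}\|u\|^3_{L^{9/2}(I'\times\T)}.
\]
Duhamel's formula and Lemma \ref{Lem:Str} therefore give
\[
\|u_M\|_{L^6(I'\times\T)}\le CM^{\eps-\frac16}Ac_M+C\eta^{\frac23}M^{-\eps}\|P_{\ge M/4}u\|_{L^6(I'\times\T)}.
\]
Put $U_M=\|P_{\ge M}u\|_6$, with $U_M=U_1$ for $M<1$, and $d_M=\sum_{M'\ge M}(M')^{2\eps}c_{M'}$. Sum sixth powers over $I'$, and then sum over frequencies. This gives
\[
U_M\le C_\eta A(1+\|u\|_6^{3/4})d_M+C\eta^{\frac23}\sup_{M'\ge M/4}U_{M'}.
\]
The sequence $d_M$ is decreasing, and $d_{M/4}\lesssim d_M$. For $\theta>0$, the number $\sup_MU_M/(d_M+\theta)$ is finite, so we can absorb the last term when $\eta$ is small. Letting $\theta\to0$,
\[
U_M\lesssim(1+\|u\|_6^{3/4})d_M\lesssim(1+\|u\|_6^{3/4})(M+N)^{2\eps}c_M.
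\]
The case $M=1$ gives $\|u\|_6\lesssim N^{8\eps}$, and \eqref{NLStr} follows.

\subsection{The flux estimate}

We complete the proof of Proposition \ref{Prop:flux}. Put $K=N^{1-\sigma}$, so that $Mc_M\le K$ for $M\le N$. By \eqref{NLStr} and Bernstein's inequality, $W=W(u(t))$ satisfies
\begin{align}
\int_IW^6\,dt\lesssim KN^\eps.
\label{W6}
\end{align}

For a symbol $m$, let
\[
\mathcal I(m)=\sum_{n_1+\dots+n_5=0}m(n_1,\dots,n_5)\prod_j\hat u(n_j),
\]
and write $\Omega=\sum n_j^3$. Let $g(\xi)=\xi\chi(\xi/N)$ and $\Psi=\sum g(n_j)$. The finite sum $\mathcal M_N=\sum\chi(n/N)|\hat u(n)|^2$ satisfies
\[
\frac d{dt}\mathcal M_N=-\frac i{10}\mathcal I(\Psi).
\]

Decompose $\mathcal I$ into blocks $N_j\le|n_j|<2N_j$. By symmetry we take $N_1\ge\dots\ge N_5$, with bounded multiplicities, and then $N_1\sim N_2$. On a block, let $\|m\|$ be the infimum of the total variations of measures on $\R^5$ whose Fourier transform agrees with $m$ there. The block of $\mathcal I(m)$ is then an average of integrals of products of translates, so it obeys H\"older's inequality with constant $\|m\|$. This norm is submultiplicative. A function of a linear form in the $n_j$ has norm at most a constant times the $L^1$-norm of its Fourier transform.

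Define
\[
h(x,y,z)=\frac16\int_{[-\frac12,\frac12]^3}g'''(\theta_1x+\theta_2y+\theta_3z)\,d\theta.
\]
Since $g$ is odd, integrating three times gives
\[
g(a+b+c)-g(a)-g(b)-g(c)=3xyz\,h(x,y,z)
\]
for $(x,y,z)=(b+c,a+c,a+b)$. Apply this to $(a,b,c)=(n_1,n_2,n_3)$ and to $(a,b,c)=(n_4,n_5,0)$, and call the two values of $h$ $h_1$ and $h_2$. With
\[
\Pi_1=(n_2+n_3)(n_1+n_3)(n_1+n_2),\qquad\Pi_2=n_4n_5(n_4+n_5),
\]
we find $\Psi=-3\Pi_1h_1-3\Pi_2h_2$ and
\begin{align}
\Omega=-3\Pi_1-3\Pi_2.
\label{factor}
\end{align}
Consequently
\begin{align}
\Psi=h_1\Omega+3\Pi_2(h_1-h_2),\qquad\|h_1\|+\|h_2\|\lesssim N^{-2}.
\label{split}
\end{align}
We divide the blocks into three cases.

\case{1} $N_4\ge N$. Here $\Psi=g(n_5)$. It vanishes unless $N_5<N$, and it has norm $O(N_5)$. By H\"older's inequality and \eqref{NLStr}, the time integral of such a block is $O(N_1^{\eps-2\sigma}N^{-2\sigma}K)$. The sum over all these blocks is $O(N^{1-5\sigma+\eps})$.

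\case{2} $N_4<N$ and $N_1\ge N/16$. The term $3\Pi_2(h_1-h_2)$ has norm $O(N^{-2}N_4^2N_5)$. The time integral of its block is
\[
\lesssim N_1^{\eps-2\sigma}N^{-2}(N_4c_{N_4})^2(N_5c_{N_5})\le N_1^{\eps-2\sigma}N^{-2}K^3,
\]
and the sum is again $O(N^{1-5\sigma+\eps})$.

Next we claim that $\|h_1\|\lesssim N_1^{-2}$. For $N_1\lesssim N$ this is in \eqref{split}. For $N_1\gg N$, both $x=-(n_1+n_4+n_5)$ and $y=-(n_2+n_4+n_5)$ have size $\sim N_1$. Integrating in $\theta_1$ and $\theta_2$ writes $h_1$ as $(xy)^{-1}$ times averages of values of $g'$. The Fourier transform of $g'$ is bounded in $L^1$, and the claim follows.

Let $\mathcal C_2$ be the sum of these blocks of $\mathcal I(h_1)$. We estimate the first two factors in $L^2$ and the others in $L^\infty$. Using $\|u_M\|_\infty\lesssim M^{1/2}$, we get
\[
|\mathcal C_2|\lesssim\sum_{N_1\gtrsim N}N_1^{-2-2\sigma+\frac32}\lesssim N^{1-5\sigma}.
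\]
The derivative of $\mathcal C_2$ is the corresponding part of $i\mathcal I(h_1\Omega)$, plus terms in which one factor $u_M$ is replaced by $\frac14P_M\partial_x(u^4)$. We have
\[
\|P_M\partial_x(u^4)\|_2\lesssim MW^3\|P_{\ge M/4}u\|_2,\qquad\|P_M\partial_x(u^4)\|_\infty\lesssim M^{1+\eps}W^4.
\]
So these terms are $O(\sum_{N_1\gtrsim N}N_1^{-1-2\sigma+\eps}W^6)$. By \eqref{W6}, their time integral is $O(N^{-3\sigma+\eps})$, and $-3\sigma\le1-5\sigma$.

\case{3} $N_1<N/16$. Here $\Psi=-N^{-2}\Omega$. Put $w=P_{<N/16}u$ and $\mathcal C_3=-N^{-2}\int w^5$. The derivative of $\mathcal C_3$ is the corresponding part of $i\mathcal I(\Psi)$, plus
\[
-\tfrac54N^{-2}\int w^4P_{<N/16}\partial_x(u^4)=\tfrac54N^{-2}\int P_{<N/16}\partial_x(w^4)\,(u^4-w^4).
\]
This is
\[
\lesssim N^{-2}W^6\|\partial_xw\|_2\|u-w\|_2\lesssim N^{-1-2\sigma+\eps}W^6,
\]
and we integrate it as in Case 2.

\medskip

The three cases show that $\mathcal M_N+\frac1{10}(\mathcal C_2+\mathcal C_3)$ varies by $O(N^{1-5\sigma+\eps})$ on $I$. All the sums above converge absolutely, which justifies differentiating block by block. This proves \eqref{flux} with $\mathcal M_N$ in place of $E_N$.

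Every solution has $|u|_\sigma<\infty$ on $I$ for some $\sigma\in(\frac13,\frac12]$. Letting $N\to\infty$ with this $\sigma$ shows that $\|u(t)\|_2$ is constant. Since $E_N=\|u\|_2^2-\mathcal M_N$, the proof is complete.

\subsection{Non-resonant estimates}

We prove Proposition \ref{Prop:red}. At least one input of $P_MF$ has frequency $\ge M/4$. So \eqref{Fphys} gives
\begin{align}
\|P_MF(a_1,\dots,a_4)\|_2\lesssim M^{1-\sigma}\sum_j|a_j|_\sigma\prod_{i\ne j}W(S(t)a_i).
\label{FL2}
\end{align}
Use \eqref{NLStr} with $N=1$ and the interpolation in Lemma \ref{Lem:Z}. They bound $W(S(t)a)=W(u(t))$ in $L^{18}([0,T])$ in terms of $R$. Then \eqref{FL2} gives the first bound in \eqref{Zbound}, and with Lemma \ref{Lem:Z} it gives the third. For $z=a-a'$, the same two estimates give
\[
\|z\|_Z\lesssim_R|z|_\sigma+\|z\|_Z^{1/3}|z|_\sigma^{2/3},
\]
and the second bound follows.

The remaining estimates are multilinear, and we normalize each input to have $Z$-norm at most $1$. Let $K\sim M^{3/5}$ be a power of two. At output frequencies $\sim M$, write $F=F^H+F^L$. In $F^H$ at least two inputs have frequency $\ge K$. In $F^L$ exactly one does. We abbreviate $F^H(a)=F^H(a,a,a,a)$.

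\case{1} \emph{The term $F^H$.} Order the dyadic input frequencies as $M_1\ge\dots\ge M_4$. Then $M_1\gtrsim M$ and $M_2\ge K$, and $M_2\sim M_1$ if $M_1\gg M$. The applications of H\"older's inequality below work for both kinds of term in \eqref{Fphys}.

Estimate the two largest inputs in $L^6_{t,x}$ and the others in $L^{18}_tL^\infty_x$. By Lemma \ref{Lem:Z}, for every $I\subset\R$ and $M'\sim M$,
\begin{align}
\|P_{M'}F^H(a)\|_{L^2(I;L^2)}\lesssim\sum M(M_1M_2)^{-\sigma+\eps}\lesssim M^{1-\frac85\sigma+\eps}.
\label{H1}
\end{align}
The same holds for $Qa$, since $Q$ is bounded on $Z$. This also gives \eqref{crude} for $Y_M$, once we identify $\dot Y_M$ below. At frequency $M$, split
\begin{align}
F^H(a)=(1-Q)F^H(a)+Q\big(F^H(a)-F^H(Qa)\big)+QF^H(Qa).
\label{Hsplit}
\end{align}

The first term has a primitive $\psi*F^H(a)$, where $|\psi(t)|\lesssim\langle M^2t\rangle^{-10}$. This primitive is smaller than \eqref{H1} by a factor $M^{-1}$ in $L^\infty L^2$, and by a factor $M^{-2}$ in $L^2(I;L^2)$. By Lemma \ref{Lem:A}(c) with $\Lambda=M^2$, it contributes $O(M^{-\frac85\sigma+\eps})$ to $G_M$.

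In the second term, telescope the difference. One input is then $(1-Q)a_{M_j}$, and
\[
\|(1-Q)a_{M_j}\|_{L^6(I;L^2)}\lesssim\min(1,M_j/M^2)M_j^{-\sigma}.
\]
Pair \eqref{Fphys} with $e^{it\tau}S(t)\phi_M$, where $\|\phi_M\|_2=1$. Estimate this test function and the two largest of the remaining inputs in $L^6_{t,x}$, and the last input in $L^{18}_tL^\infty_x$. Uniformly in $I$ and $\tau$, we obtain
\begin{align*}
\Big\|\int_Ie^{-it\tau}P_M\big(F^H(a)-F^H(Qa)\big)dt\Big\|_2&\lesssim\sum M\min\Big(1,\frac{M_1}{M^2}\Big)(M_1M_2)^{-\sigma+\eps}\\
&\lesssim M^{-\frac85\sigma+\eps}+M^{1-4\sigma+\eps}.
\end{align*}
The outer $Q$ averages this over translated intervals. By Lemma \ref{Lem:A}(a), \eqref{H1} and \eqref{numerology}, the contribution to $G_M$ is $O(M^{-\beta+\eps})$.

In the third term, $Qa$ has time frequencies in $[-\Lambda_1,\Lambda_1]$. So only $|\Omega|\le5\Lambda_1=M^2/10$ survives the outer $Q$. Suppose that two of $-n,n_1,\dots,n_4$ sum to zero. The other three are nonzero and sum to zero, and $\Omega$ is three times their product. If one of these three has size $|n|$, then $|\Omega|\ge M^2$. Otherwise exactly one $n_j$ equals $n$, and the symbol in \eqref{F} vanishes. Thus no such terms survive. By \eqref{OmegaL} below, $F^L$ has no terms with $|\Omega|\le M^2/10$. The third term in \eqref{Hsplit} is therefore $\dot Y_M$.

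\case{2} \emph{The term $F^L$.} Let $k=n_2+n_3+n_4$. In the following sums, $|n_2|,|n_3|,|n_4|<K$ and $k\ne0$. For $|n|\sim M$,
\[
\widehat{F^L}(n)=in\sum e^{it\Omega}\hat a(n-k)\hat a(n_2)\hat a(n_3)\hat a(n_4).
\]
Since $K^3\ll M^2$ for large $M$,
\begin{align}
\Omega=-3kn(n-k)+O\big(\max_{j\ge2}|n_j|^3\big),\qquad|\Omega|\sim|k|M^2,
\label{OmegaL}
\end{align}
and $|\Omega|\ge M^2$ when $|n|\ge M$. For $M\le|n|<2M$, define
\[
\widehat{\B(b;b_2,b_3,b_4)}(n)=\sum\frac n\Omega e^{it\Omega}\hat b(n-k)\prod_{j=2}^4\hat b_j(n_j),
\]
and let $\B_M=\B(a;a,a,a)$. On $[0,T]$,
\begin{align}
P_MF^L=\dot\B_M-3\B(a;\dot a,a,a)-\B(F^H;a,a,a)-\B(F^L;a,a,a).
\label{NF}
\end{align}

By Young's inequality, for each fixed $k$,
\begin{align}
\sum_{n_2+n_3+n_4=k}\prod_j|\hat b_j(n_j)|\le\|P_{<K}b_2\|_2\|\hat b_3\|_{\ell^{4/3}}\|\hat b_4\|_{\ell^{4/3}}.
\label{Young}
\end{align}
Also $\|\hat a\|_{\ell^{4/3}}\lesssim|a|_\sigma$. Since $|n/\Omega|\lesssim(M|k|)^{-1}$, the map $b\mapsto\B(b;a,a,a)$ has norm $O(M^{-1+\eps})$ on both $\FL^{0,1}$ and $L^2$. The $L^2$ bound gives \eqref{Gbound} for $\B_M$. With \eqref{FL2}, it also gives \eqref{crude}.

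For inputs which are constant in time, $\B$ is a sum of exponentials in $(x,t)$. Its $\A$-norm is at most the sum of the moduli of the coefficients. The $\ell^1$-norm of the high-frequency input is at most $CM^{1/2}$ times its $L^2$-norm. By superposition we obtain \eqref{Bbound}, even with $M^{-\frac12-\sigma+\eps}$ in place of $M^{-\beta}$.

In $L^2([0,T];L^2)$, the second term on the right of \eqref{NF} is $O(M^{-1-\sigma+\eps}K^{1-\sigma})$. By \eqref{H1}, the third is $O(M^{-\frac85\sigma+\eps})$. By Lemma \ref{Lem:A}, their primitives are admissible parts of $G_M$.

It remains to treat $\B(F^L;a,a,a)$. Its Fourier coefficient is
\begin{align}
\sum\frac{in(n-k)}\Omega e^{it\Omega^*}\hat a(n-k-k')\prod_{j=2}^4\hat a(n_j)\hat a(n_j'),
\label{hept}
\end{align}
where $|n_j'|<K$, $k'=n_2'+n_3'+n_4'\ne0$, and
\[
\Omega^*=(n-k-k')^3-n^3+\sum_{j=2}^4\big(n_j^3+(n_j')^3\big).
\]

\case{2.a} $k+k'=0$. By \eqref{OmegaL},
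\[
\frac{n(n-k)}\Omega=-\frac1{3k}+O\Big(\frac{\max_{j\ge2}|n_j|^3}{k^2M^2}\Big).
\]
The contribution of $-\frac1{3k}$ changes sign when the primed and unprimed variables are exchanged, so it vanishes. We discard it before passing to multilinear forms. By \eqref{Young}, the error is $O(M^{-2-\sigma}K^{3-\sigma})=O(M^{-\frac15-\frac85\sigma})$ in $L^\infty L^2$, which is admissible.

\case{2.b} $k+k'\ne0$. Now $|\Omega^*|\sim|k+k'|M^2$. Let $\B'$ be this part of \eqref{hept} with the extra factor $(i\Omega^*)^{-1}$. Its symbol is $O(M^{-2}|k|^{-1}|k+k'|^{-1})$, so \eqref{Young} gives $\|\B'\|_{L^\infty L^2}\lesssim M^{-2-\sigma+\eps}$.

The term we must estimate equals $\dot\B'$ minus seven terms, each containing one factor $\dot a$. These seven are $O(M^{-1-\sigma+\eps})$ in $L^2L^2$, and so are admissible. Summing directly in \eqref{hept} also gives $\|\dot\B'\|_{L^2L^2}\lesssim KM^{-\sigma+\eps}$. By Lemma \ref{Lem:A}(c) with $\Lambda=M^2$,
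\[
[\B']_{[0,T]}\lesssim M^{-\frac25-\sigma+\eps}\lesssim M^{-\beta+\eps}.
\]
We include $\B'(t)-\B'(0)$ in $G_M$. This completes the proof of Proposition \ref{Prop:red}.

\subsection{Resonant estimates}

Proposition \ref{Prop:res} rests on a counting lemma. Fix $N_1\ge\dots\ge N_5$. Let $\Gamma$ be the set of $(n_1,\dots,n_5)$ such that $N_j\le|n_j|<2N_j$, $\sum n_j=0$, no two entries sum to zero, and $\Omega=\sum n_j^3$ satisfies $|\Omega|\le N_1^2/10$. Put $D=N_2N_3N_4N_5/N_1^3$.

\begin{lemma}
If $\Gamma$ is nonempty, then $D\gtrsim1$. Let $\Gamma_J$ be the part of $\Gamma$ where $\Omega$ lies in an interval $J$ of length $\Lambda\in[1,N_1^{1/2}]$. For $S\subset\{1,\dots,5\}$, let $C_S$ be the largest number of points of $\Gamma_J$ which agree in the coordinates indexed by $S$. Then
\[
C_{\{1\}},\,C_{\{2\}}\lesssim N_1^\eps\Lambda D,\qquad C_S\lesssim N_1^\eps\Lambda\ \text{ if }|S|=2,\qquad C_S\lesssim1\ \text{ if }|S|=3.
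\]
\label{Lem:count}
\end{lemma}

\begin{proof}
Fix $\Omega$ and any two coordinates. By \eqref{factor}, the three pairwise sums of the other coordinates have a prescribed product. This product is nonzero and $O(N_1^3)$. The divisor bound leaves $O(N_1^\eps)$ choices, which proves the estimate for $|S|=2$.

Next, $N_2>N_1/8$. If $N_4>N_1/200$, then $D\sim N_5\ge1$, and $n_5$ takes $O(D)$ values. Otherwise, put $k=n_3+n_4+n_5=-(n_1+n_2)\ne0$. Then
\[
\Omega/3=k\big(n_1n_2-n_3n_4-n_3n_5-n_4n_5\big)+n_3n_4n_5,
\]
and the bracket has modulus at least $N_1^2/16$. Since $|\Omega|/3\le N_1^2/30$, we get $1\le|k|\lesssim D$. In either case $D\gtrsim1$. Moreover, once $n_1$ or $n_2$ is fixed, a second coordinate takes $O(D)$ values. This gives the bounds for $C_{\{1\}}$ and $C_{\{2\}}$.

Finally, $1\lesssim D\le N_4^2/N_1$, so $\Lambda\lesssim N_4$. Fix three coordinates and call the other two $x$ and $y$. Their sum $\ell$ is fixed and nonzero, and $4(x^3+y^3)=\ell^3+3\ell d^2$ with $d=x-y$. As $\max(|x|,|y|)\ge N_4$, we have $|\ell d|\gtrsim N_4$ unless $d=0$. Two solutions $d,d'$ satisfy $|\ell||d^2-(d')^2|\lesssim\Lambda$. Hence $\big||d|-|d'|\big|\lesssim1$.
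\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:res}]
Suppose that $t_S\ge0$ satisfy $\sum_St_S=1$ and $\sum_{S\ni j}t_S=1/p_j$ for each $j$. For $f_j\ge0$, H\"older's inequality applied to the functions $\prod_{j\in S}f_j(n_j)^{p_j}$ gives
\begin{align}
\sum_{\Gamma_J}\prod_jf_j(n_j)\le\prod_SC_S^{t_S}\prod_j\|f_j\|_{\ell^{p_j}}.
\label{Holder}
\end{align}
We use two choices of weights.

First let every $p_j$ lie in $[2,\frac52]$, and put $\kappa=\frac12(3-\sum1/p_j)\in[\frac14,\frac12]$. Take $t_{\{1\}}=t_{\{2\}}=\kappa/2$. After subtracting these weights from $1/p_1$ and $1/p_2$, we are left with five numbers in $[0,1-\kappa]$ whose sum is $3(1-\kappa)$. Such a vector is $1-\kappa$ times a convex combination of indicator vectors of three-element sets. This supplies the remaining weights, and the constant in \eqref{Holder} is $O(N_1^\eps(\Lambda D)^\kappa)$.

Second, let one exponent $p_i$ be $\infty$ and the other four be $\frac52$. Choose $l\in\{1,2\}$ with $l\ne i$. Give weight $\frac25$ to $\{l\}$, and weight $\frac15$ to each pair among the three indices other than $i$ and $l$. For $\Lambda=1$ the constant is $O(N_1^\eps D^{2/5})$.

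By superposition, and since $\tau$ is arbitrary, we may assume that every $b_j$ is constant in time. Test $h$ against a sequence in $\ell^2$ or in $\ell^\infty$. After reordering, the frequencies $-n,n_1,\dots,n_4$ lie in a set $\Gamma$ as above, with $N_1=N$ and the same value of $D$. We have
\[
\Big|\int_Ie^{it(\Omega-\tau)}dt\Big|\lesssim\frac1{\Lambda+|\Omega-\tau|}.
\]
Split the range of $\Omega$ into $O(N^2)$ intervals $J$ of length $\Lambda$. The suprema of this bound over the intervals $J$ add up to $O(\Lambda^{-1}\log(2N))$.

For the $L^2$ estimate, $m+1$ exponents equal $2$ and $4-m$ equal $\frac52$. The first choice of weights then has $\kappa=\frac{9-m}{20}$. For the $\ell^1$ estimate, use the second choice with $\Lambda=1$, together with $\ell^2\subset\ell^{5/2}$. The factor $M$ comes from the symbol $in/4$. This proves \eqref{res}.
\end{proof}

\end{document}
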